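\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{remar}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\g}{\mathbf{g}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Einstein metrics by surgery on many circles}
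\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the product of a circle with a nondegenerate closed Einstein
manifold of positive scalar curvature and dimension $n\geq 3$ admits an
Einstein metric of positive scalar curvature after surgery on sufficiently
many of the circles. In particular, for every $n\geq 3$ and all large $k$,
the connected sum of $k$ copies of $S^2\times S^{n-1}$ carries such a metric.
\end{abstract}

\maketitle

\section{Introduction}

Let $(B,g_0)$ be a closed connected Einstein manifold of dimension $n\geq 3$
with $\Ric_{g_0}=(n-1)g_0$. Choose $N$ distinct points $p=(p_1,\dots,p_N)$
of $B$ and small disjoint balls $D_i$ around them, and let
\[
X_p:=\Big(\big(B-\textstyle\bigcup_i D_i\big)\times S^1\Big)\ \cup\
\bigsqcup_i\big(\del D_i\times D^2\big)
\]
be the result of surgery on the circles $\{p_i\}\times S^1$ of $B\times S^1$.
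By Myers' theorem, $B\times S^1$ has no metric of positive Ricci curvature.
This paper asks whether $X_p$ has an Einstein metric of positive scalar
curvature. For $B=S^n$, the manifold $X_p$ is the connected sum of $N-1$
copies of $S^2\times S^{n-1}$. The question is then part of the problem of
finding Einstein metrics on the classical examples of Sha and Yang.

\begin{teor}\cite{SY}
For $a,b\geq 2$ and $k\geq 1$, the manifold $\#k\,(S^a\times S^b)$ has a
metric of positive Ricci curvature.
\end{teor}

For $S^2\times S^{n-1}$, Einstein metrics have been found in the two lowest
dimensions.

\begin{teor}\cite{BG,Kol,Oz,CS2}
For $n=3,4$ and every $k\geq 1$, the manifold $\#k\,(S^2\times S^{n-1})$ has
an Einstein metric of positive scalar curvature.
\end{teor}

The five-dimensional metrics are Sasakian. The case of large $k$ is due to
Koll\'ar \cite{Kol}, and the earlier cases are described in \cite{BG}. The
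four-dimensional case is very recent. It is due to Ozuch \cite{Oz} and to
Chu and Stern \cite{CS2}; the latter work with metrics invariant under a
two-torus. To our knowledge, the corresponding statement for large $k$ was
open for every $n\geq 5$, and no surgery theorem of this kind was known over
a general base.

\medskip

We call $(B,g_0)$ \emph{nondegenerate} if it has no infinitesimal Einstein
deformation, that is, if $\Delta_E=\nabla^*\nabla-2\mathring{R}$ is injective
on transverse traceless tensors \cite[Chapter 12]{Be}. Killing fields are
allowed, and no symmetry or stability is required. We prove the following.

\begin{teor}\label{main}
Let $(B,g_0)$ be nondegenerate, of any dimension $n\geq 3$. There is $N_0$
such that, for every $N\geq N_0$, the manifold obtained from $B\times S^1$
by surgery on $N$ circles $\{p_i\}\times S^1$ carries a smooth
$O(2)$-invariant metric $\g_N$ with
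\[
\Ric_{\g_N}=(n-2)\,\g_N .
\]
As $N\to\infty$, these manifolds converge to $(B,g_0)$ in the
Gromov--Hausdorff sense.
\end{teor}

Away from the $p_i$, the metric $\g_N$ is close to the product of $g_0$ with
a circle of length comparable to $N^{-1/(n-2)}$. Near each $p_i$ it is close
to a small copy of the Riemannian Schwarzschild metric on
$\R^2\times S^{n-1}$. The points become uniformly distributed in $B$.

\begin{remar}
The proof gives no explicit value of $N_0$. It says nothing about small $N$
or about degenerate bases.
\end{remar}

Our starting point is the balancing idea of Arezzo and Pacard \cite{AP}. In
their construction of K\"ahler metrics of constant scalar curvature, each
bubble acts on the base as a Dirac mass of definite sign. The total mass
shifts the constant in the equation, and the points are chosen so that what
remains is orthogonal to the cokernel. Here the length $V$ of the circle has
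to satisfy $-\Delta V=(n-2)V$, which has no positive solution on $B$. The
Schwarzschild bubbles are point sources of the right sign to remove this
obstruction. For $V$ close to $1$ the equation becomes
\[
-\Delta V=(n-2)\Big(1-\tau\sum_i\delta_{p_i}\Big),\qquad
\tau:=\frac{\Vol(B)}{N}.
\]
Two difficulties are new. The total mass is of order one, so the number of
bubbles must tend to infinity, and together they change the linearized
operator on $B$. Moreover, each bubble brings $n$ obstructions of its own,
so the points have to solve $nN$ equations.

\medskip

To describe these equations, set
\[
d:=\tau^{1/n},\qquad \rho:=d/\log N .
\]
We write $a\lesssim b$, or $a=O(b)$, if $|a|\leq Cb$ with $C$ independent of
$N$ and $p$. We write $a\preceq b$, or $a=\tO(b)$, if
$|a|\leq C_\eta N^\eta b$ for every $\eta>0$. The integer $N$ is always
assumed large. In \S2 we define a function $b_x$ of integral $\tau$, radial
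about $x\in B$ and supported in the ball of radius $2\rho$. Let $G$ be the
Green operator of $-\Delta_{g_0}$, equal to zero on constants, and put
\[
\nu:=\sum_i b_{p_i}-1,\qquad u:=G\nu,\qquad
\delta=\delta(p):=d+\sup_B|\nabla u| .
\]
We say that $p$ is \emph{admissible} if $\dist(p_i,p_j)>10\rho$ for $i\neq j$
and $\delta(p)<d^{1/(n+3)}$. In \S4.1 we define an explicit self-adjoint
operator $K$, comparable to $G$. It gives the Coulomb type energy
\[
D(p):=\tfrac12\int_B\nu\,K\nu .
\]

The existence part of Theorem~\ref{main} follows from the next two
statements.

\begin{prop}\label{reduction}
There is a smooth function $F$ on the open set of admissible configurations
such that
\begin{equation}\label{force}
|\nabla_{p_i}(F-D)|\preceq\tau\,\delta^2,\qquad i=1,\dots,N,
\end{equation}
and with the following property. If $p$ is a critical point of $F$, then
$X_p$ carries a smooth $O(2)$-invariant metric $\g$ with $\Ric_\g=(n-2)\g$
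and $|\g-\bar g|_{\bar g}\preceq\delta$, where $\bar g$ is the explicit
metric \eqref{gbar}.
\end{prop}

\begin{lemma}\label{points}
Every smooth function $F$ on the admissible configurations which satisfies
\eqref{force} has a local minimum $p$ at which $\delta(p)\preceq d$ and
$\dist(p_i,p_j)\gtrsim d$ for $i\neq j$.
\end{lemma}

No nondegeneracy of the minima of $D$ is needed.

\medskip

Several other ideas are borrowed. Anderson \cite{An} used Schwarzschild
surgeries to build collapsing metrics with almost vanishing Ricci curvature.
Lindquist and Wheeler \cite{LW} proposed replacing cosmological dust by many
black holes, and Korzy\'nski \cite{Kor} studied this limit for initial data.
The zeroth order term created by many small holes is that of Cioranescu and
Murat \cite{CM}. The construction resembles Kapouleas' doubling of minimal
surfaces \cite{KM}, for which Chu and Stern \cite{CS1} located the necks by
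means of a Coulomb energy. The separation argument in \S6 adapts an
unpublished argument of Lieb (see \cite{RS}).

\medskip

Here are three applications, which are discussed in \S7 and \S8.

\begin{corol}\label{sums}
For every $n\geq 3$ there is $k_0$ such that $\#k\,(S^2\times S^{n-1})$ has
an Einstein metric of positive scalar curvature for all $k\geq k_0$.
\end{corol}

\begin{corol}\label{groups}
Every finite subgroup of $O(n+1)$ acting freely on $S^n$, $n\geq 3$, is the
fundamental group of closed Einstein $(n+1)$-manifolds with positive scalar
curvature and arbitrarily large second Betti number.
\end{corol}

In dimension four, cyclic groups occur for the quotients constructed in
\cite{Oz}. Corollary~\ref{groups} also gives, for instance, the binary
icosahedral group.

\begin{corol}\label{static}
For $B$ and $N$ as in Theorem~\ref{main}, the complement of $N$ balls in $B$
carries a static vacuum solution with positive cosmological constant, bounded
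by $N$ nondegenerate horizons of equal surface gravity.
\end{corol}

\section{Weighted spaces}

We first describe the approximate metric and then the norms attached to it.
The group $O(2)$ acts on the circle factor, whose coordinate is $\theta$.
\emph{All tensors are assumed $O(2)$-invariant.} Thus vector fields have no
$\del_\theta$ component, and metrics have the form $g+V^2d\theta^2$. We call
the directions tangent to $B$ horizontal, and write
$v(h):=\frac12h(\del_\theta,\del_\theta)$ for a symmetric tensor $h$. For a
horizontal metric $\gamma$ and a function $f$, set
\[
\g[\gamma,f]:=(1+f)^{\frac4{n-2}}\,\gamma
+\Big(\frac{1-f}{1+f}\Big)^2d\theta^2 .
\]

Let $g_E$ be the Euclidean metric of $\R^n$ and $r=|x|$. There is a unique
$\beta>0$ for which $g_M:=\g[g_E,r^{2-n}]$, with $r>1$ and
$\theta\in\R/\beta\mathbb Z$, extends smoothly across $r=1$. This is the
Riemannian Schwarzschild metric, a complete Ricci-flat metric on
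$M=\R^2\times S^{n-1}$.

Define $m$, $\e$ and $\rho_1$ by
\[
2|S^{n-1}|\,m=\tau,\qquad \e^{n-2}=m,\qquad \rho_1^{\,n-1}=m .
\]
The ratios $\e/\rho_1$ and $\rho_1/\rho$ are bounded by a negative power of
$N$. Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$
and to $0$ on $[2,\infty)$.

Let $p$ be admissible. On $B$, let $r$ be the distance to the nearest $p_i$.
Near $p_i$ we use normal coordinates, with Euclidean metric $g_E$. Put
\begin{equation}\label{gbar}
\gamma:=g_0+\chi\Big(\frac r{8\e}\Big)(g_E-g_0),\qquad
f:=\chi\Big(\frac r\rho\Big)\,m\,r^{2-n},\qquad \bar g:=\g[\gamma,f],
\end{equation}
with $r\geq\e$ and $\theta\in\R/\e\beta\mathbb Z$. This is a smooth metric on
$X_p$. It equals $\e^2g_M$ where $r\leq8\e$, and $g_0+d\theta^2$ where
$r\geq2\rho$. For $r\leq3\rho$ we have
\begin{equation}\label{jets}
|\del^j(\gamma-g_E)|\lesssim r^{2-j},\qquad
|\del^jf|\lesssim m\,r^{2-n-j}.
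\end{equation}
Integrals and $L^2$ products on $X_p$ are taken for the measure
$(\e\beta)^{-1}d\mathrm{vol}_{\bar g}$.

The regions $\rho\leq r\leq2\rho$ are called \emph{shells}. On a shell, the
Euclidean integral of $\frac2{n-2}\Delta_{g_E}f$ is $2|S^{n-1}|m=\tau$. We
define $b_{p_i}$ to be this function on the $i$-th shell and $0$ elsewhere,
multiplied by the constant $1+O(\rho^2)$ which makes its $g_0$-integral
exactly $\tau$. The same formula defines $b_x$ for every $x\in B$, and
\[
|\nabla^jb_x|\preceq d^{-j},\qquad \int_B|b_x|\lesssim\tau .
\]
Schauder estimates with arbitrarily small H\"older exponent give
\begin{equation}\label{hessu}
|\nabla^2u|\preceq1 .
\end{equation}

Let $s:=\max(\e,\min(r,\rho))$. Our weights are
\[
w_1:=1+m\,s^{1-n},\qquad w_2:=m\,s^{-n}.
\]
They satisfy
\begin{equation}\label{weights}
s\,w_1\lesssim1,\qquad w_1^2+|\Rm_{\bar g}|\lesssim w_2,\qquad
\int_{B_{3\rho}(p_i)}w_2\preceq m .
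\end{equation}
Moreover $w_1\leq2$ where $r\geq\rho_1$, and $w_2\preceq1$ where
$r\geq\rho/2$.

For a tensor $T$, let $|T|_s(x)$ be the scale invariant $C^{0,1/2}$ norm
$\sup|T|+s^{1/2}[T]_{1/2}$ on the ball of radius $s(x)/10$ about $x$. Away
from $r=\e$ we unwrap the circle, so these balls have bounded geometry after
rescaling.

\begin{defin}
For a symmetric tensor $h$ on $X_p$ we set
\[
\|h\|:=\sup|h|+\sup w_1^{-1}|\nabla h|_s .
\]
A \emph{source} is a linear functional
$e(h)=\int\la e_0,h\ra+\la e_1,\nabla h\ra$. Its norm is
\[
\|e\|_*:=\inf\big(\sup w_2^{-1}|e_0|+\sup w_1^{-1}|e_1|_s\big),
\]
the infimum being taken over all such representations.
\end{defin}

By \eqref{weights}, changing the connection by $O(w_1)$ gives equivalent
norms. We use this without comment when passing between $\bar g$, the product
metric and coordinates. For tensors on $B\times S^1$ we put
$s_1:=\max(s,\rho_1)$ and
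\[
\|k\|_B:=\sup|k|+\sup|\nabla k|_{s_1}.
\]
Finally, we will use the cutoff functions $\zeta:=\chi(r/4\e)$ and
$\chi_0:=1-\chi(r/16\e)$.

\section{The structure of the equation}

The solutions of $\Ric_\g=(n-2)\g$ on $X_p$ are the critical points of
\[
\cS(\g):=-\frac1{\e\beta}\int_{X_p}(R_\g-2\Lambda)\,d\mathrm{vol}_\g,\qquad
2\Lambda:=(n-1)(n-2).
\]
Invariant variations suffice, since the Einstein tensor of an invariant
metric is invariant. For any reference metric $\hat g$, an integration by
parts gives
\begin{equation}\label{firstorder}
\cS(\g)=\frac1{\e\beta}\int\Big(Q_1(\g)(\hat\nabla\g,\hat\nabla\g)
+Q_2(\g)(\Rm_{\hat g})+Q_3(\g)\Big)d\mathrm{vol}_{\hat g},
\end{equation}
where the $Q_j$ are universal smooth functions of $\hat g^{-1}\g$.

\medskip

We now fix a gauge. Let $A_0$ be the orthogonal projection of symmetric
tensors onto trace-free horizontal ones, and let
\[
A:=A_0+\chi(r/2\e)\,(I-A_0).
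\]
Then $A_0\leq A\leq I$, with $A=I$ for $r\leq2\e$ and $A=A_0$ for $r\geq4\e$.
For $c\in T_{p_i}B$, viewed as a constant vector field in normal coordinates,
define
\[
c\cdot Z_i:=A\,\Lie_{\zeta c}\,\bar g
\quad\text{on }\{4\e\leq r\leq8\e\}\text{ near }p_i,
\]
and extend it by zero. This tensor is smooth, because $c$ is conformal
Killing for $g_E$, and it is $O(|c|/\e)$. The same formulas with $\e=1$
define $A$ and $Z$ on $M$.

If $\xi$ is a conformal Killing field of $B$, put $\hat\xi:=(1-\zeta)\xi$.
Then
\begin{equation}\label{ckf}
A\,\Lie_{\hat\xi}\,\bar g=-\sum_i\xi(p_i)\cdot Z_i
+O(\|\xi\|_{L^2})\,\mathbf 1_{\{r\leq16\e\}} .
\end{equation}
Let $\Pi$ be the $L^2$ projection onto the orthogonal complement of the
fields $\hat\xi$. We will look for critical points of
\[
I_p(h):=\cS(\bar g+h)-\tfrac12\big\|\Pi\,\dv_{\bar g}(Ah)\big\|_{L^2}^2
\]
on the space $\mathcal H_p$ of tensors with $\la h,Z_i\ra_{L^2}=0$ for all
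$i$. The trace-free gauge and the minus sign are chosen to make the operator
$K$ positive.

Write
\[
dI_p(h)=e_p+Ph+Q(h),
\]
where $e_p=d\cS(\bar g)$ and $P$ is the Hessian at $0$. By
\eqref{firstorder} with $\hat g=\bar g$, the source $Q(h)$ has $e_1$ of the
form $h*\nabla h$, and $e_0$ of the form
$\nabla h*\nabla h+O(w_1)\,h*\nabla h+O(w_2)\,h*h$. The coefficients depend
smoothly on $h$. Hence, by \eqref{weights}, for $h,h'$ of small norm,
\begin{equation}\label{quad}
\|Q(h)-Q(h')\|_*\lesssim(\|h\|+\|h'\|)\,\|h-h'\| .
\end{equation}

Let $L$ be the differential operator obtained in place of $P$ when $\Pi$ is
omitted. By \eqref{ckf}, for $\xi$ of unit norm, the source
$A\Lie_{\hat\xi}\bar g$ has norm $O(\e)$ and
\begin{equation}\label{smallproj}
|\la\dv(Ah),\hat\xi\ra_{L^2}|\lesssim N\e^{n-1}\|h\|\lesssim\e\|h\|.
\end{equation}
Therefore $\|(P-L)h\|_*\lesssim\e^2\|h\|$.

\medskip

The operator $L$ is formally self-adjoint. It is elliptic on $X_p$ where
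$r<2\e$, and it is an elliptic system on the quotient by the circle where
$r>\e$. To see this, let $z\neq0$ be a covector, horizontal in the second
case. Note that $A(z\odot Y)=0$ forces $Y=0$. Suppose that the symbol of $L$
at $z$ kills $h$, and let $W=(Ah)z$. Pairing with $z\odot W$ and using the
Bianchi identity gives $\la A(z\odot W),z\odot W\ra=0$, so $W=0$. Thus the
symbol of the linearized Ricci tensor kills $h$, which means that
$h=z\odot Y$. Then $W=0$ gives $Y=0$.

The interior estimates and regularity theory for elliptic systems \cite{DN}
therefore apply to invariant tensors. We use them in divergence form.

\begin{lemma}\label{error}
We have
\[
e_p(h)=2(n-1)\int_B\chi_0\,\nu\,v(h)+\int\la e',h\ra,
\]
where $e'$ is supported in $\{r\leq2\rho\}$ and $|e'|\preceq m\,r^{2-n}$. In
particular $\|e'\|_*\preceq d^2$. Where $r\geq8\e$, the derivative of $e'$
with respect to $p_i$ is $\tO(m\,r^{1-n})$.
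\end{lemma}

\begin{proof}
For $\g=g+V^2d\theta^2$, the variation of $\cS$ in $V$ is
$-(R_g-2\Lambda)\,d\mathrm{vol}_g$. Its variation in $g$ is
\[
V\big(\Ric_g-\tfrac12R_g\,g+\Lambda g\big)-\nabla^2V+(\Delta V)g .
\]
At $(g_0,1)$ the first expression is $-2(n-1)\,d\mathrm{vol}_{g_0}$ and the
second vanishes.

Next take $\g[g_E,f]$ and $\Lambda=0$. Both expressions vanish for
$r\leq\rho$. To first order in $f$, the second vanishes and the first is
$\frac{4(n-1)}{n-2}\Delta_{g_E}f$. The remaining terms on the shell are
$O(m^2\rho^{2-2n})=\tO(m\rho^{2-n})$.

The terms not yet accounted for contain both $f$ and one of $\gamma-g_E$,
$\Lambda$. They are $O(m\,r^{2-n})$ by \eqref{jets}. Where $r\leq32\e$, all
of $e_p$ is $O(1)$. Differentiating in $p_i$ costs a factor $1/r$.
\end{proof}

We end this section with the infinitesimal uniqueness of the Schwarzschild
metric. Results of this kind are known by separation of variables \cite{IK}.
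We prove the statement we need directly, using the two conformal metrics of
Bunting and Masood-ul-Alam \cite{BM}.

\begin{prop}\label{nohair}
Let $h$ be a smooth invariant solution of the linearized equation
$\Ric'(h)=0$ on $(M,g_M)$, with $\del^jh=O(r^{2-n+\frac14-j})$ for all $j$.
Then $h=\Lie_Yg_M$ for a smooth invariant vector field $Y=O(r^{1/4})$.
\end{prop}

\begin{proof}
Write $g_M=g+V^2d\theta^2$. The pair $(g,V)$ is defined on $\R^n-\{0\}$.
Under the inversion $\iota(x)=x/r^2$, the metric $g$ is even and $V$ is odd.
Since $h$ is smooth on $M$, it gives a smooth variation $(\dot g,\dot V)$
with the same parities, which does not change $|\nabla V|$ on $\{V=0\}$. This
variation solves the linearization of
\[
V\Ric_g=\nabla^2V,\qquad \Delta_gV=0,\qquad R_g=0 .
\]

Let $\gamma_\pm=\big(\frac{1\pm V}2\big)^{4/(n-2)}g$. The conformal change
formula gives, for trace-free parts,
\[
(1+V)^2\Ric^\circ_{\gamma_+}-(1-V)^2\Ric^\circ_{\gamma_-}
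=4\,(V\Ric_g-\nabla^2V)^\circ .
\]
Moreover $R_{\gamma_\pm}=0$ on solutions. For Schwarzschild,
$\gamma_+=g_E$ and $\gamma_-=\iota^*g_E$. Let $h_\pm$ be the variations of
$\gamma_\pm$, so that $h_-=\iota^*h_+$. Then $\Ric'_{\gamma_\pm}(h_\pm)$ is
trace-free, and the identity above says that the endomorphism valued density
\[
T:=\gamma_+^{-1}\Ric'_{\gamma_+}(h_+)\,d\mathrm{vol}_{\gamma_+}
=\gamma_-^{-1}\Ric'_{\gamma_-}(h_-)\,d\mathrm{vol}_{\gamma_-}
\]
is $\iota$-invariant. So is the trace-free part of $\gamma_+^{-1}h_+$, which
equals that of $g^{-1}\dot g$. Since $\iota$ reverses the Euler field
$x\cdot\del$, we get
\begin{equation}\label{virial}
\int_{\R^n}\la\Ric'_{g_E}(h_+),\,x\cdot\del h_+\ra\,dx=0 .
\end{equation}

Here $h_+=O(r^{2-n+1/4})$ at infinity. Because $\dot V/(1-V)=O(r^{1/4})$ at
infinity, we also have $h_+=O(r^{-1/4})$ at the origin. Derivatives obey the
corresponding bounds. So the integral converges absolutely, $h_+$ and
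$x\cdot\del h_+$ lie in $\dot H^1(\R^n)$, and the linearized scalar curvature
of $h_+$ vanishes on $\R^n$ as a distribution.

Let $t(z)$ be the restriction of the Fourier transform $\hat h_+(z)$ to
$z^\perp$. The vanishing of the linearized scalar curvature means that
$\tr t=0$, and then the transform of $\Ric'(h_+)$ is $\frac12|z|^2t$. On such
tensors, the form $\mathcal B(h,k)=\int\la\Ric'(h),k\ra$ is thus symmetric
and nonnegative. Differentiating its scaling law gives
\[
2\mathcal B(h_+,x\cdot\del h_+)=(2-n)\mathcal B(h_+,h_+).
\]
By \eqref{virial}, $t=0$. So the whole linearized curvature of $h_+$
vanishes, and $h_+=\Lie_Yg_E$ on the simply connected set $\R^n-\{0\}$. As
$\del^2Y$ is a combination of the $\del h_+$, we have $Y=O(r^{1/4})$ at
infinity after subtracting a rotation.

Subtract $\Lie_Y(g,V)$ from $(\dot g,\dot V)$. What is left fixes $\gamma_+$
and varies $\gamma_-=\psi^{-2}g_E$ at $\psi=r^2$, with vanishing linearized
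Ricci tensor. The trace-free part of this equation gives
$\dot\psi=a\,r^2+b\cdot x+c$, and its trace gives $c=0$. We remove $b$ by
adding a translation to $Y$. The term $a\,r^2$ rescales the Schwarzschild
solution and changes $|\nabla V|$ on $\{V=0\}$, which a Lie derivative does
not do. Hence $a=0$ and $(\dot g,\dot V)=\Lie_Y(g,V)$.

Finally, $Y-\iota_*Y$ preserves $(g,V)$, so it is a rotation. It is then both
even and odd under $\iota$, so it vanishes. Therefore $Y$ defines a smooth
invariant vector field on $M$.
\end{proof}

\section{Mapping properties}

\subsection{The operator on $B$}

As \S4.3 will show, the combined effect of the bubbles is to add
$2\int V^{n-1}d\mathrm{vol}_{g_0}$ to the functional. We therefore consider,
for $g+V^2d\theta^2=g_0+d\theta^2+k$,
\[
I_B(k):=-\int_BV(R_g-2\Lambda)\,d\mathrm{vol}_g
-\tfrac12\|\dv(A_0k)\|^2_{L^2}+2\int_BV^{n-1}d\mathrm{vol}_{g_0}.
\]
This functional is critical at $k=0$. Its Hessian there is an elliptic
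self-adjoint operator
\[
L_B=L_0+\cD .
\]
Here $L_0$ comes from the first two terms and agrees with $L$ where
$r\geq2\rho$. The zeroth order term $\cD$ is the Hessian of $2V^{n-1}$ as a
function of $k$.

By the Lichnerowicz--Obata theorem, the nonzero eigenvalues of
$-\Delta_{g_0}$ satisfy $\lambda\geq n$, with equality only on the round
sphere. Let $P_1$ be the projection onto the eigenspace $\lambda=n$. For
$\lambda>n$ put
\[
q(\lambda):=(n-1)(n-2)+\frac{(n-1)\lambda^2}{(n-2)(\lambda-n)}
+\frac{n^2\lambda}{2(\lambda-n)^2}>0 .
\]
We define $K$ to be $0$ on constants, $1$ on the eigenspace $\lambda=n$, and
$\frac{n-1}{(n-2)q(\lambda)}$ on the eigenspaces $\lambda>n$.

\begin{prop}\label{base}
The operator $L_B$ is invertible. If $\int_B\nu=0$ and $L_Bk$ is the source
$h\mapsto-2(n-1)\int_B\nu\,v(h)$, then
\[
v(k)=-(n-2)(K-P_1)\nu .
\]
\end{prop}

\begin{proof}
Write the horizontal part of $k$ as $k^{TT}+\Lie_Xg_0+2\phi\,g_0$, with
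$k^{TT}$ transverse traceless and $X$ orthogonal to the conformal Killing
fields. Let $v=v(k)$. The linearization of $(R_g-2\Lambda)d\mathrm{vol}_g$ is
$2(n-1)(\dv X-\Delta\phi)\,d\mathrm{vol}_{g_0}$. Combining this with the
second variation of $\int(R_g-2\Lambda)d\mathrm{vol}_g$ at its critical point
$g_0$ \cite[Chapter 4]{Be}, we find that the quadratic term of $I_B$ is
\begin{multline*}
\int_B\Big(\tfrac14\la\Delta_Ek^{TT},k^{TT}\ra
-(n-1)(n-2)\big(|\nabla\phi|^2-n\phi^2-v^2\big)\\
-2(n-1)\big(\nabla v\cdot\nabla\phi+v\dv X\big)
-\tfrac12\big|\dv(\Lie_Xg_0)^\circ\big|^2\Big).
\end{multline*}
If $-\Delta\psi=\lambda\psi$, then
$\dv(\Lie_{\nabla\psi}g_0)^\circ=-\frac{2(n-1)}n(\lambda-n)\nabla\psi$. Write
$X=X_0+\nabla\psi$ with $\dv X_0=0$, and expand $\phi,\psi,v$ in
eigenfunctions. The form then splits into blocks.

The block of $k^{TT}$ is nondegenerate by hypothesis, and that of $X_0$ is
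negative definite. For $\lambda=0$ the block is $(n-1)(n-2)(n\phi^2+v^2)$.
For $\lambda=n$ there is no $\psi$, and the block is
$(n-1)\big((n-2)v^2-2n\,v\phi\big)$. It is nondegenerate, and the equation
for $\phi$ gives $v=0$. For $\lambda>n$ the block is
\[
(n-1)(n-2)\big(v^2-(\lambda-n)\phi^2\big)+2(n-1)\lambda\,v(\psi-\phi)
-\frac{2(n-1)^2}{n^2}\lambda(\lambda-n)^2\psi^2 .
\]
Eliminating $\phi$ and $\psi$ leaves $q(\lambda)v^2$. So $L_B$ is injective,
hence invertible. With the given source, the equation in this block is
$q(\lambda)v=-(n-1)\nu$.
\end{proof}

The multiplier of $K$ is positive on all nonzero eigenvalues. For $\lambda>n$
it is a rational function of the form $\lambda^{-1}+O(\lambda^{-2})$.
Consequently
\begin{equation}\label{KG}
G\lesssim K\lesssim G,\qquad K-G=RG=R'K,
\end{equation}
where the inequalities are between quadratic forms, and $R,R'$ are
pseudodifferential operators of order $-2$. Such operators map $L^\infty$ to
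$C^1$ and $C^1$ to $C^2$. The kernels of $G$ and $K$ are both
\begin{equation}\label{kernel}
c_n\dist(x,y)^{2-n}+O\big(\dist(x,y)^{3-n}\big),\qquad c_n>0 .
\end{equation}

\begin{lemma}\label{outer}
If a source $e$ on $B$ has $|e_0|\leq m\,s_1^{-n}$ and $|e_1|_{s_1}\leq1$,
then $\|L_B^{-1}e\|_B\preceq1$.
\end{lemma}

\begin{proof}
For $0<a\leq\frac12$ we have $\|e_1\|_{C^{0,a}}\lesssim\rho_1^{-a}$. By
Schauder estimates with $a$ small, the contribution of $e_1$ is $\tO(1)$ in
$C^1$.

The Green matrix of $L_B$ and its gradient are $O(\dist^{1-n})$. So for $e_0$
it suffices to show that
\[
\int_B\dist(x,y)^{1-n}\,m\,s_1(y)^{-n}\,dy\preceq1 .
\]
The ball $B_{3\rho}(p_i)$ nearest to $x$ contributes
$\tO(m\,s_1(x)^{1-n})=\tO(1)$. On each of the other balls, the first factor
varies by a bounded ratio and the weight has average $\tO(1)$. Outside the
balls the weight is $\tO(1)$.

Finally, $s_1|e_0|\leq1$, so interior estimates on balls of radius $s_1/5$
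bound the H\"older seminorm of the gradient.
\end{proof}

\subsection{The operator on $M$}

Let $L_M$ be the analogue of $L$ on $(M,g_M)$ with $\Lambda=0$, and let
$\cV Y:=\dv(A\Lie_Yg_M)$. Both operators are elliptic and formally
self-adjoint. For large $r$ they are systems on $\R^n$. Their coefficients of
order $2-j$ differ by $O(r^{2-n-j})$ from those of a homogeneous elliptic
system with constant coefficients, whose fundamental solution has degree
$2-n$.

We use the standard theory of such operators \cite{LM,Ba}, which rests only
on this fundamental solution and on interior estimates. Let the operator act
from sections which are $O(r^a)$ in the scaled $C^{1,1/2}$ norm to sources
with $e_0=O(r^{a-2})$ and $e_1=O(r^{a-1})$, the latter in the scaled
$C^{0,1/2}$ norm. For $2-n<a<0$ it is Fredholm, its kernel does not depend on
$a$, and its range is the annihilator of its kernel. If this kernel is
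trivial, then for $0<a<1$ the operator is onto, and each element of its
kernel is a constant plus a decaying term.

We also need the following fact, valid on $\{r\leq R\}$ for any $R\geq4$:
\begin{equation}\label{rot}
A\Lie_Yg_M=0\quad\Longrightarrow\quad Y\text{ is a rotation of }\R^n .
\end{equation}
Indeed, $Y$ is a conformal Killing field of $g_E$. It preserves $V$ where
$1<r<2$, so it is tangent to all the spheres there. By Liouville's
classification it is a rotation.

If $\cV Y=0$ and $Y$ decays, then $Y=O(r^{2-n+\eta})$ for every $\eta>0$.
Integration by parts and \eqref{rot} give $Y=0$. Hence $\cV$ is an
isomorphism for $2-n<a<0$. Its solutions with growth $O(r^{1/4})$ are the
fields
\[
Y_c=(1-\zeta)c+y_c,\qquad c\in\R^n,\qquad y_c=O(r^{2-n+\eta}).
\]

\begin{prop}\label{inner}
Let $2-n<a<0$. For each source $e$ of weight $a$ there are a unique $h$ of
weight $a$ and a unique $c\in\R^n$ such that
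\[
L_Mh=e+c\cdot Z,\qquad \la h,Z\ra_{L^2}=0 .
\]
The map $e\mapsto h$ is bounded.
\end{prop}

\begin{proof}
Let $h$ be a decaying element of the kernel and $W=\dv(Ah)$. The Bianchi
identity gives $\cV W=0$. So $W=0$ and $\Ric'(h)=0$. By
Proposition~\ref{nohair}, the kernel consists exactly of the tensors
$h_c=\Lie_{Y_c}g_M$.

We have $c\cdot Z=-A\Lie_{(1-\zeta)c}\,g_M$. Since $\dv(Ah_c)=0$, the tensor
$Ah_c$ is orthogonal to $\Lie_{y_c}g_M$. Therefore
\[
\la c\cdot Z,h_c\ra_{L^2}=-\la Ah_c,h_c\ra_{L^2},
\]
which is negative for $c\neq0$ by \eqref{rot}. So the tensors $c\cdot Z$ pair
nondegenerately with the kernel, and the Fredholm alternative concludes the
proof.
\end{proof}

\subsection{Extension of constant tensors}

We now compute how one bubble responds to a constant perturbation. Consider
$g^\flat:=\g[g_E,f]$ on the copy of $M$ given by $\{r\geq\e\}\subset\R^n$.
Let $L^\flat$ be the analogue of $L$ for $g^\flat$ with $\Lambda=0$.

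\begin{lemma}\label{corrector}
There is a linear map $k\mapsto H[k]$, from constant tensors on
$\R^n\times S^1$ to smooth tensors on $M$, with the following properties for
$|k|\leq1$.
\begin{enumerate}
\item $H[k]=k$ for $r\geq2\rho$, and $\la H[k],Z\ra_{L^2}=0$.
\item $|\nabla^jH[k]|\lesssim\e^{-j}$ for $r\leq2\e$, and
$|\del^j(H[k]-k)|\preceq m\,r^{2-n-j}$ for $r\geq2\e$.
\item $L^\flat H[k]$ is supported in the shell and is $\tO(1)$ there. For
every constant $k'$ with $|k'|\leq1$,
\[
(L^\flat H[k])(k')=\tau\,\cD(k,k')+\tO(m\,d^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $g_E+d\theta^2+tk=g_t+V_t^2d\theta^2$, and consider
\begin{equation}\label{family}
(1+f_t)^{\frac4{n-2}}g_t+V_t^2\Big(\frac{1-f_t}{1+f_t}\Big)^2d\theta^2,
\qquad f_t:=\Big(\frac{\e V_t}{|x|_{g_t}}\Big)^{n-2}.
\end{equation}
A linear change of the variable $x$ identifies this metric with
$\e^2V_t^2g_M$. So it is Ricci-flat, and smooth for the same period of
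$\theta$. Pull it back to $\{r\geq\e\}$ by odd diffeomorphisms which are
these linear maps near $r=\e$ and the identity for $r\geq2\e$. Its derivative
$H'$ at $t=0$ satisfies $\Ric'(H')=0$ and $H'-k=O(m\,r^{2-n})$.

By \S4.2 and scaling, there is $Y$ such that $H'+\Lie_Y(\e^2g_M)$ is
annihilated by $\dv A$, with $|\del^jY|\preceq m\,r^{3-n-j}$ for
$r\leq2\rho$. We may take $Y$ linear in $k$ and invariant under
$x\mapsto-x$.

Now replace $f_t$ by $\chi(r/\rho)f_t$ in \eqref{family}, and call the
resulting pulled back family $\g_t$. Define
\[
H[k]:=\dot\g_0+\Lie_{\chi(r/\rho)Y}\,g^\flat .
\]
This tensor is invariant under $x\mapsto-x$, while $Z$ changes sign. This
gives (1). Property (2) and the first sentence of (3) follow from the
construction.

It remains to pair $L^\flat H[k]$ with $k'$. The gauge term contributes
$-\int\la\dv AH[k],\dv Ak'\ra$. The first factor is supported in the shell,
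where both factors are $\tO(d)$. So this term is $\tO(md^2)$.

The Hessian of $\cS$ applied to the Lie derivative is the Lie derivative of
the tensor density $d\cS(g^\flat)$. This is supported in the shell and is
$\tO(d^2)$, so it also contributes $\tO(md^2)$.

Finally, the computation of Lemma~\ref{error} applies to the flat metric
$g_t$, with $mV_t^{n-2}$ in place of $m$. Let $\dot V$ be the variation of
$V$ at $V_t$ in the direction $k'$. Then
\[
d\cS(\g_t)(k')=2(n-1)\,\tau\,V_t^{n-2}\,\dot V+\tO(md^2),
\]
and the $t$-derivative of the error obeys the same bound. The main term is
$\tau$ times the differential of $2V^{n-1}$. Differentiating at $t=0$ gives
(3).
\end{proof}

\section{Gluing the bubbles to the base}

In this section we prove Proposition~\ref{reduction}. The configuration $p$
is admissible throughout. In particular, every quantity which is
$\tO(\delta)$ tends to $0$ as $N\to\infty$.

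\subsection{The linear problem}

Let $k$ be a tensor on $B\times S^1$. Let $k_i$ be its value at $p_i$, viewed
as a constant tensor in normal coordinates. Define $Tk$ on $X_p$ by
\[
Tk:=H[k_i]+\chi_0\,(k-k_i)\quad\text{over }B_{3\rho}(p_i),\qquad
Tk:=k\quad\text{elsewhere}.
\]
By Lemma~\ref{corrector}, $Tk\in\mathcal H_p$ and $\|Tk\|\preceq\|k\|_B$.

\begin{lemma}\label{transplant}
We have $\|PTk-\chi_0L_Bk\|_*\preceq\delta\,\|k\|_B$.
\end{lemma}

\begin{proof}
Assume that $\|k\|_B=1$. We may replace $P$ by $L$. Near $p_i$ we have
$|k-k_i|\lesssim r$. By \eqref{jets}, the source
\[
L(\chi_0(k-k_i))-\chi_0L_0(k-k_i)
\]
is supported in $\{r\leq2\rho\}$, with $e_1=O(mr^{2-n})$ and
$e_0=O(mr^{1-n})$. Its norm is $O(\rho)$.

Next,
\[
(L-L^\flat)H[k_i]-\chi_0L_0k_i=\tO(mr^{2-n}).
\]
Indeed, the left side is $O(1)$ for $r\leq32\e$. Beyond that, each of its
terms contains one of $\gamma-g_E$, $\Lambda$ and also one of $f$,
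$H[k_i]-k_i$. This source has norm $\tO(d^2)$.

By Lemma~\ref{corrector}, the components of
$L^\flat H[k_i]-b_{p_i}\cD k_i$ are supported in the shell, are $\tO(1)$,
and have integral $\tO(md^2)$. Subtract a term of size $\tO(d^2)$ to make the
integrals vanish. What is left is the divergence of a field supported near
the shell, with $|e_1|_s\preceq\rho$. So this source has norm $\tO(d)$.

Up to sources of norm $\tO(d)$, we have shown that
\[
LTk-\chi_0L_Bk=\sum_ib_{p_i}\cD k_i-\chi_0\cD k
=\chi_0\,\nu\,\cD k+\sum_ib_{p_i}\cD(k_i-k).
\]
The last sum is $\tO(d)$. Since $\nu=-\Delta u$, the first term on the right
is the source
\[
h\longmapsto\int_B\nabla u\cdot\nabla\big(\chi_0\cD(k,h)\big).
\]
By \eqref{hessu} we have $|\nabla u|_{s_1}\preceq\delta$, so its norm is
$\tO(\delta)$.
\end{proof}

\begin{prop}\label{inverse}
For every source $e$ there are a unique $h\in\mathcal H_p$ and unique vectors
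$c_i$ such that
\[
Ph=e+\sum_ic_i\cdot Z_i .
\]
Moreover $\|h\|\preceq\|e\|_*$.
\end{prop}

\begin{proof}
Let $\|e\|_*=1$. Near $p_i$, the source $\chi(r/\rho_1)e$ has
$e_0=O(mr^{-n})$ and $e_1=O(mr^{1-n})$. Apply Proposition~\ref{inner} to it,
after scaling by $\e$, with $a$ arbitrarily close to $2-n$. The solution
$h_i$ satisfies $|h_i|+r|\nabla h_i|_s\preceq mr^{2-n}$ for $r\leq4\rho_1$.
Put
\[
h^{in}:=\sum_i\chi(r/2\rho_1)\,h_i .
\]
Then $h^{in}\in\mathcal H_p$ and $\|h^{in}\|\preceq1$. By \eqref{jets},
replacing the model operator by $P$ creates an error of norm
$\tO(\rho_1^2)$. Up to this error and a combination of the $Z_i$, the source
$e-Ph^{in}$ equals a source $e^{out}$ of norm $\tO(1)$ supported in
$\{r\geq\rho_1\}$. It consists of $(1-\chi(r/\rho_1))e$ and the commutators
with the cutoff.

View $e^{out}$ as a source on $B$ and let $k=L_B^{-1}e^{out}$. By
Lemmas~\ref{outer} and~\ref{transplant}, the tensor $h^{in}+Tk$ has norm
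$\tO(1)$ and solves the equation up to a source of norm $\tO(\delta)$. This
is less than $\frac12$, so iteration gives an exact solution with the stated
bound.

The map $(h,c)\mapsto\big(Ph-\sum c_i\cdot Z_i,\ (\la h,Z_i\ra)_i\big)$ is
therefore onto. It has index zero, because $L$ is elliptic and self-adjoint.
Hence it is also injective.
\end{proof}

\subsection{Perturbation of $\bar g$}

Let $k_p$ be the tensor associated with $\nu$ in Proposition~\ref{base}.
Writing $\nu=-\Delta u$ and using Lemma~\ref{outer}, we get
$\|k_p\|_B\preceq\delta$. By Lemmas~\ref{error} and~\ref{transplant},
\[
\|e_p+PTk_p\|_*\preceq\delta^2 .
\]
Proposition~\ref{inverse}, the estimate \eqref{quad} and the contraction
principle now give $h_p\in\mathcal H_p$ and vectors $c_i$ such that
\begin{equation}\label{solution}
dI_p(h_p)=\sum_ic_i\cdot Z_i,\qquad \|h_p\|\preceq\delta,\qquad
\|h_p-Tk_p\|\preceq\delta^2 .
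\end{equation}
The solution is unique in the ball of radius $d^{1/(2n+6)}$, and it is smooth
by elliptic regularity. The linearization at $h_p$ is still invertible. Identify
nearby manifolds $X_p$ by diffeomorphisms. The implicit function theorem and
uniqueness then show that
\[
E(p):=I_p(h_p)
\]
is a smooth function of $p$. We define
\[
F(p):=-\frac{E(p)}{2(n-1)(n-2)}+\tfrac12\|P_1\nu\|_{L^2}^2 .
\]

To differentiate $E$, let $p(t)$ be obtained by moving $p_i$ along a geodesic
with unit velocity $c$. By \eqref{solution}, for \emph{any} smooth family of
tensors $h_t$ on $X_{p(t)}$ with $h_0=h_p$,
\begin{equation}\label{envelope}
c\cdot\nabla_{p_i}E=\frac d{dt}\Big|_{t=0}
\Big(I_{p(t)}(h_t)-\sum_j\la c_j\cdot Z_j,h_t\ra_{L^2}\Big).
\end{equation}
We will use two different families. In both, $\Theta_t$ is the map which
identifies the normal coordinates at $p_i$ with those at $p_i(t)$ by parallel
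transport. Its velocity is $c+O(r^2)$. In these moving coordinates, $\bar g$
does not depend on $t$ for $r\leq8\e$, the function $f$ does not depend on
$t$, and $|\del^j\dot\gamma|\lesssim r^{2-j}$.

\subsection{The force on a bubble}

We prove \eqref{force}. In the normal coordinates at $p_i$, put
\[
\Psi_t(x):=x+\chi(r/\rho_1)\big(\Theta_t(x)-x\big).
\]
Define $h_t$ at $\Psi_t(x)$ to be the push-forward of $h_p(x)$ by the linear
map $I+\chi(r/\rho_1)(d\Theta_t(x)-I)$. Thus $h_t$ is constant in the moving
coordinates for $r\leq\rho_1$, and $h_t=h_p$ for $r\geq2\rho_1$. In
particular $h_t\in\mathcal H_{p(t)}$, and the sum in \eqref{envelope}
vanishes. Write
\[
I_p(h)=\cS(\bar g)+e_p(h)+\mathcal R_p(h).
\]
We differentiate the three terms in turn.

\medskip

\emph{The constant term.} The number $\cS(\bar g)$ is its value for the
product metric plus one correction for each ball $B_{2\rho}(p_j)$. In the
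moving coordinates, the integrand of the $i$-th correction has $t$-derivative
$O(ms^{2-n})$. So this term contributes $O(m\rho^2)$.

\medskip

\emph{The remainder.} Use \eqref{firstorder} with
$\hat g=\g[\gamma,\chi(r/8\e)f]$, which is the product metric for
$r\geq16\e$. Then $|\hat\nabla\bar g|\lesssim w_1$ and
$|\Rm_{\hat g}|\lesssim w_1^2$. If $\Pi$ is omitted, $\mathcal R_p(h)$ is
therefore the integral of a quadratic expression in $(\hat\nabla h,w_1h)$
with bounded coefficients. These coefficients depend smoothly on $h$, and for
$r\geq16\e$ they depend on $p$ only through $f$ and $\del f$. The
$t$-derivative of the integrand is bounded by $\|h_p\|^2$ times
\begin{itemize}
\item $O(r^2w_1^2)=O(1)$ on $\{r\leq\rho_1\}$, in the moving coordinates;
\item $O(1/\rho_1)$ on $\{\rho_1\leq r\leq2\rho_1\}$, after the change of
variables $\Psi_t$;
\item $O(w_2)$ on $\{2\rho_1\leq r\leq2\rho\}$, where only $f$ changes.
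\end{itemize}
Since $\rho_1^{n-1}=m$, the total is $\tO(m\delta^2)$ by \eqref{weights}.

Restoring $\Pi$ adds a quadratic form in the finitely many numbers
\eqref{smallproj}. Their $t$-derivatives are $O(\e^{n-1}\|h_p\|)$, and that
of the Gram matrix of the $\hat\xi$ is $O(m)$. This also contributes
$\tO(m\delta^2)$.

\medskip

\emph{The linear term.} The integral over $\{r\leq8\e\}$ does not depend on
$t$. Outside this set we use fixed coordinates and Lemma~\ref{error}. The
motion of the inner boundary and of $\chi_0$ contributes
$\tO(\e^{n-1}\delta)$. The derivative of $e'$ contributes $\tO(m\rho\delta)$.
The derivative of $h_t$ is $\tO(w_1\delta)$ and is supported in
$\{r\leq2\rho_1\}$, so it contributes $\tO(m\rho_1\delta)$. There remains the
derivative $\dot b$ of $b_{p_i(t)}$. As $\delta\geq d$, we conclude that
\[
c\cdot\nabla_{p_i}E=2(n-1)\int_B\dot b\;v(h_p)+\tO(m\delta^2).
\]

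The function $\dot b$ is supported in the shell, with $\int\dot b=0$ and
$\int|\dot b|\lesssim m/\rho$. On the shell,
$|\nabla(h_p-k_p)|\preceq\delta^2$ by \eqref{solution} and
Lemma~\ref{corrector}. So we may replace $v(h_p)$ by $v(k_p)$, and
Proposition~\ref{base} gives
\[
c\cdot\nabla_{p_i}E=-2(n-1)(n-2)\int_B\dot b\,(K-P_1)\nu+\tO(m\delta^2).
\]
This is \eqref{force}.

\subsection{Removing the gauge}

Let $\g=\bar g+h_p$ and $Y=-\frac12\Pi\dv(Ah_p)$. Equation \eqref{solution}
reads
\begin{equation}\label{sigma}
d\cS(\g)=\la\sigma,\cdot\,\ra_{L^2},\qquad
\sigma:=A\Lie_Y\bar g+\sum_ic_i\cdot Z_i .
\end{equation}
We have to show that $\sigma=0$ at a critical point of $F$. Put
\[
\tn{Y,c}^2:=\int\big(|\nabla Y|^2+w_2|Y|^2\big)+m\sum_i|c_i|^2 .
\]
Clearly $\|\sigma\|_{L^2}\lesssim\tn{Y,c}$. The converse is a Korn
inequality.

\begin{lemma}\label{korn}
If $\Pi Y=Y$ and $\sigma$ is given by the second formula in \eqref{sigma},
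then $\tn{Y,c}\preceq\|\sigma\|_{L^2}$.
\end{lemma}

\begin{proof}
On $M$, use Korn's inequality on $\{r\leq2\}$ and its trace-free version
\cite{Da}, valid for $n\geq3$, on $\{\frac32\leq r\leq4\}$. Together with
\eqref{rot}, compactness and scaling, they give a rotation $R_i$ near each
$p_i$ such that
\begin{equation}\label{localkorn}
\int_{r\leq4\e}|\nabla(Y-R_i)|^2+\e^{-2}|Y-R_i|^2
\lesssim\int_{r\leq4\e}|\sigma|^2 .
\end{equation}
Define a vector field $\hat Y$ on all of $B$. Near $p_i$ let
\[
\hat Y:=\begin{cases}
c_i+R_i+(1-\chi(r/2\e))(Y-R_i), & r\leq4\e,\\
Y+\zeta c_i, & r\geq4\e,
\end{cases}
\]
and let $\hat Y=Y$ elsewhere. Then
$\|(\Lie_{\hat Y}\gamma)^\circ\|_{L^2(B)}\lesssim\|\sigma\|_{L^2}$.

We have $\gamma-g_0=O(\e)$ in $C^1$. So the elliptic estimate for the
conformal Killing operator of $B$ bounds $\|\hat Y\|_{H^1}$ by a constant
times $\|\sigma\|_{L^2}$ plus the products $\int_B\la\hat Y,\xi\ra$, for
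$\xi$ in a basis of conformal Killing fields. Each such product differs from
$\la Y,\hat\xi\ra_{L^2}=0$ by $\tO(d^2)\tn{Y,c}$, because
$ms^{2-n}\leq\rho^2w_2$. Thus
\[
\|\hat Y\|_{H^1}\preceq\|\sigma\|_{L^2}+d^2\tn{Y,c}.
\]

On each ball $B_{3\rho}(p_i)$, split $\hat Y$ into its mean and the rest. Use
\eqref{weights} for the mean, and Hardy's inequality with
$w_2\lesssim r^{-2}$ for the rest. This gives
$\int_Bw_2|\hat Y|^2\preceq\|\hat Y\|_{H^1}^2$. On $B_\e(p_i)$ we have
$\hat Y=c_i+R_i$, so
\[
m|c_i|^2+\e^n|\del R_i|^2\lesssim\int_{B_\e(p_i)}w_2|\hat Y|^2 .
\]
With \eqref{localkorn} we obtain
$\tn{Y,c}\preceq\|\hat Y\|_{H^1}+\|\sigma\|_{L^2}$, and the lemma follows.
\end{proof}

We now apply \eqref{envelope} with a second family. Let
$\Phi_t:X_p\to X_{p(t)}$ be induced by $x\mapsto x+\zeta\,(\Theta_t(x)-x)$.
Choose $h_t$ so that $\Phi_t^*(\bar g_{p(t)}+h_t)=\g$. The term $\cS$ is then
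constant in $t$.

Pull everything back to $X_p$, and let $\dot{\bar g}$ be the derivative of
$\Phi_t^*\bar g_{p(t)}$. It is supported in $\{4\e\leq r\leq2\rho\}$, where
$A$ is a projection. We have
\[
|\nabla^j\dot{\bar g}|+|\nabla^j\dot A|\lesssim m\,r^{1-n-j},\qquad
A\dot{\bar g}=c\cdot Z_i+O(\e)\mathbf 1_{\{r\leq16\e\}} .
\]
The variation $-\dot{\bar g}$ of $h_t$ contributes
$\la\sigma,\dot{\bar g}\ra_{L^2}$ to \eqref{envelope}.

The other contributions come from the variation of $\dv$, $A$, the $L^2$
product, $\Pi$ and $Z_i$. Since $|h_p|\preceq\delta$ and
$|\nabla h_p|+|Y|\preceq\delta w_1$, the first three give
$\tO(\delta)\int w_2|Y|$, integrated over $B_{2\rho}(p_i)$. The variation of
$\Pi$ pairs $Y$ with the derivatives of the $\hat\xi$, which are $O(1/\e)$ on
$\{4\e\leq r\leq8\e\}$. The coefficients are $\tO(\e\delta)$ by
\eqref{smallproj}, so the same bound holds. The variation of $Z_i$ and of the
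pairing with it gives $\tO(\delta m|c_i|)$. Altogether,
\[
\big|\nabla_{p_i}E-\la\sigma,Z_i\ra_{L^2}\big|\preceq
\delta\int_{B_{2\rho}(p_i)}w_2|Y|+\delta\,m|c_i|
+\e\int_{B_{16\e}(p_i)}|\sigma| .
\]

The functional $\cS$ is invariant under diffeomorphisms, so
$\la\sigma,\Lie_{Y'}\g\ra_{L^2}=0$ for every $Y'$. Also
$|\Lie_{Y'}h_p|\preceq\delta(|\nabla Y'|+w_1|Y'|)$. By the Cauchy--Schwarz
inequality and \eqref{weights}, we obtain for all $(Y',c')$
\begin{equation}\label{bianchi}
\Big\la\sigma,\ \Lie_{Y'}\bar g+\sum_ic_i'\cdot Z_i\Big\ra_{L^2}
=\sum_ic_i'\cdot\nabla_{p_i}E+\tO(\delta)\,\tn{Y,c}\,\tn{Y',c'} .
\end{equation}

Assume now that $p$ is a critical point of $F$. If $B$ is not the round
sphere, then $P_1=0$ and $\nabla E=0$. On the sphere, symmetry shows that
$\int b_x\ell=\tau'\ell(x)$ for every first eigenfunction $\ell$, with a
constant $\tau'=\tau(1+O(\rho^2))$. So in all cases
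\[
\nabla_{p_i}E=m\,\nabla\ell(p_i),
\]
where $\ell$ is a positive multiple of $P_1\nu$.

The field $\xi=\nabla\ell$ is conformal Killing. Take $Y'=\hat\xi$ and
$c_i'=\xi(p_i)$ in \eqref{bianchi}. Then
$\tn{Y',c'}\preceq\|\ell\|_{L^2}$, and by \eqref{ckf} the left side is
$O(\e)\|\sigma\|_{L^2}\|\ell\|_{L^2}$. For every $\phi\in C^1(B)$ we have
$\int\nu\phi=\int\nabla u\cdot\nabla\phi$, and hence
\begin{equation}\label{equi}
\Big|\tau\sum_i\phi(p_i)-\int_B\phi\Big|\lesssim\delta\,\sup|\nabla\phi| .
\end{equation}
In particular $m\sum|\nabla\ell(p_i)|^2\gtrsim\|\ell\|_{L^2}^2$. We conclude
that
\begin{equation}\label{ell}
\|\ell\|_{L^2}\preceq\delta\,\tn{Y,c}.
\end{equation}

Finally take $(Y',c')=(Y,c)$ in \eqref{bianchi}. With
$S=\Lie_Y\bar g+\sum c_i\cdot Z_i$ we have $\sigma=AS$. Since
$0\leq A\leq I$, the left side is at least $\|\sigma\|_{L^2}^2$. By
\eqref{ell} and Lemma~\ref{korn},
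\[
\|\sigma\|_{L^2}^2\preceq\delta\,\tn{Y,c}^2\preceq\delta\,\|\sigma\|_{L^2}^2 .
\]
So $\sigma=0$, and $\g$ is Einstein by \eqref{sigma}. This proves
Proposition~\ref{reduction}. \qed

\section{Solving the constraints}

This section contains the proof of Lemma~\ref{points}. We minimize $F$ on the
compact set
\[
\mathcal C:=\{p\in B^N\ :\ \dist(p_i,p_j)\geq100\rho\text{ for }i\neq j,
\quad D(p)\leq d\},
\]
and show that the minimum lies in the interior.

\begin{lemma}\label{nonempty}
The set $\mathcal C$ is not empty, and $\delta\preceq d^{1/(n+2)}$ on
$\mathcal C$. In particular its elements are admissible.
\end{lemma}

\begin{proof}
By \cite{GL}, for all large $N$ there is a partition of $B$ into $N$ sets
$\Omega_i$ of volume $\tau$, with
$B_{cd}(p_i)\subset\Omega_i\subset B_{Cd}(p_i)$ and $c,C$ independent of $N$.
Each function $b_{p_i}-\mathbf 1_{\Omega_i}$ is $\tO(1)$ and has integral
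zero. The Poincar\'e inequality on the balls $B_{Cd}(p_i)$, which have
bounded overlap, gives $\|\nabla u\|_{L^2}\preceq d$. By \eqref{KG},
$D(p)\preceq d^2$, so $p\in\mathcal C$.

For any $p\in\mathcal C$, \eqref{KG} gives $\|\nabla u\|_{L^2}^2\lesssim d$.
With \eqref{hessu} this yields $\sup|\nabla u|^{n+2}\preceq d$.
\end{proof}

From now on $p$ minimizes $F$ on $\mathcal C$, and $\delta=\delta(p)$. Put
\[
U:=K\nu,\qquad U_i:=K(\nu-b_{p_i}).
\]
The kernel bounds give $|Kb_x|\preceq d^2$ and $|\nabla Gb_x|\preceq d$.
Together with \eqref{hessu} and \eqref{KG}, they show that
\begin{equation}\label{Ui}
\begin{gathered}
|U-U_i|\preceq d^2,\qquad |\nabla U|\lesssim\delta,\qquad
|\nabla^2U|\preceq1,\\
-\Delta U_i=\sum_{j\neq i}b_{p_j}+O(1).
\end{gathered}
\end{equation}

\begin{lemma}\label{move}
There is $\kappa$, with $0\leq\kappa\preceq\delta^2$, such that
\[
U_i(p_i)\leq U_i(x)+\kappa\,\dist(x,p_i)+d^2
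\]
for every $i$ and every $x$ at distance at least $100\rho$ from all $p_j$,
$j\neq i$.
\end{lemma}

\begin{proof}
Let $p'$ be obtained by replacing $p_i$ with $x$. Join $p_i$ to $x$ by a
minimizing geodesic, and divert it along the boundaries of the disjoint balls
$B_{20\rho}(p_j)$, $j\neq i$. The new path has length $O(\dist(x,p_i))$.
Moving $p_i$ along it changes $\nabla u$ by $\tO(d)$, so all the intermediate
configurations are admissible. By \eqref{force},
\[
\big|(F-D)(p')-(F-D)(p)\big|\leq\tau\kappa\,\dist(x,p_i),\qquad
\kappa\preceq\delta^2 .
\]
If $D(p')\leq D(p)$, then $p'\in\mathcal C$, and so $F(p')\geq F(p)$. Whether
or not this is the case, we get
\[
D(p')-D(p)\geq-\tau\kappa\,\dist(x,p_i).
\]

On the other hand,
\[
D(p')-D(p)=\int_B(b_x-b_{p_i})\,U_i
+\tfrac12\int_Bb_xKb_x-\tfrac12\int_Bb_{p_i}Kb_{p_i}.
\]
By \eqref{kernel}, the last two terms cancel up to
$O(\tau^2\rho^{3-n})=\tO(\tau d^3)$. On $B_{2\rho}(x)$, both $U_i$ and
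$\Delta U_i$ are $O(1)$. So the means of $U_i$ over the geodesic spheres in
this ball differ from $U_i(x)$ by $O(\rho^2)$. As $b_x$ is radial,
$\int b_xU_i=\tau\,(U_i(x)+O(\rho^2))$. The same holds at $p_i$. Since
$\rho/d\to0$, the lemma follows.
\end{proof}

The next step extends this inequality to all points of $B$. The functions
$b_{p_j}$ may change sign, so we first replace them by nonnegative ones. Near
$p_j$, let $\phi_j$ be a smooth radial function which equals $\frac2{n-2}f$
for $r\geq\rho/2$ and is superharmonic for $g_E$ on $\{r\leq\rho\}$. We take
it to be a rescaling of one fixed profile. Then $\phi_j$ is supported in
$B_{2\rho}(p_j)$, and
\[
|\phi_j|\preceq d^2,\qquad -\Delta\phi_j=b_j^+-b_{p_j}+\tO(d^2),
\]
where $b_j^+\geq0$ is supported in $B_\rho(p_j)$ and has integral at least
$\tau/2$.

For $a\in\{0,1\}$ consider
\[
\Psi:=U_i+\sum_{j\neq i}\phi_j+a\,\dist(\cdot,p_i)^2 .
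\]
By \eqref{Ui} and the Laplacian comparison theorem,
$-\Delta\Psi\geq\sum_{j\neq i}b_j^+-C$ in the sense of distributions. Apply
the maximum principle to $\Psi-\min\Psi\geq0$ on $B_d(p_j)$, using the
Dirichlet Green function of this ball. We get
\begin{equation}\label{lieb}
\Psi(x)-\min\Psi\geq c\,\tau\,\big(\dist(x,p_j)+\rho\big)^{2-n}-Cd^2,\qquad
j\neq i,
\end{equation}
with $c,C>0$ independent of $N$. Outside this ball, \eqref{lieb} is trivial
for $C$ large.

By \eqref{lieb}, a minimum point of $\Psi$ is at distance $\gtrsim d$ from
all $p_j$, $j\neq i$. So Lemma~\ref{move} applies to it. The $\phi_j$,
$j\neq i$, vanish at this point and at $p_i$. For $a=0$ we obtain
\begin{equation}\label{values}
U(p_i)-\min U\preceq\kappa+d^2 .
\end{equation}
For $a=1$, using $\kappa t\leq t^2+\kappa^2$, we obtain
$\Psi(p_i)\leq\min\Psi+\kappa^2+d^2$. By \eqref{Ui} and \eqref{lieb}, this
has the two consequences
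\begin{gather}
U(p_i)\leq U(x)+\dist(x,p_i)^2+\tO(\kappa^2+d^2)\qquad\text{for all }x\in B,
\label{touch}\\
\tau\,\dist(p_i,p_j)^{2-n}\lesssim\kappa^2+d^2\qquad\text{for }j\neq i .
\label{separate}
\end{gather}

\begin{lemma}\label{boot}
At the minimum $p$ we have $\delta\preceq d$.
\end{lemma}

\begin{proof}
In \eqref{touch}, take $x$ at distance $\kappa+d$ from $p_i$ in the direction
$-\nabla U(p_i)$. Since $|\nabla^2U|\preceq1$, we get
$|\nabla U(p_i)|\preceq\kappa+d$. The same bound then holds on the closed
ball $B_{2\rho}(p_i)$.

Outside these balls $\Delta u=1$. Integrating this equation over a ball which
misses them shows that its radius is $O(\delta)$. So every point of $B$ is
within $O(\delta)$ of some $p_i$. By \eqref{values} and
$|\nabla U|\lesssim\delta$, the oscillation of $U$ is $\tO(\delta^2)$. As $U$
has mean zero and $U-u=R'U$, it follows that
$|\nabla(U-u)|\preceq\delta^2$. Hence $|\nabla u|\preceq\delta^2+d$ on the
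balls $B_{2\rho}(p_i)$.

Outside them $\Delta u$ is constant and $\Ric_{g_0}>0$, so $|\nabla u|^2$ is
subharmonic by Bochner's formula. Therefore $\delta\preceq\delta^2+d$. Since
$\delta$ is bounded by a negative power of $N$, the quadratic term can be
absorbed.
\end{proof}

Lemma~\ref{boot} gives $\kappa\preceq d^2$. So \eqref{separate} shows that
$\dist(p_i,p_j)\gtrsim d$, which is larger than $100\rho$. It also gives
$D(p)\lesssim\delta^2\preceq d^2$, which is smaller than $d$. Thus $p$ is an
interior point of $\mathcal C$, and Lemma~\ref{points} is proved. \qed

\section{Geometric interpretation of the solutions}

Let $p$ be given by Lemma~\ref{points}, and let $\g_N$ be the Einstein metric
of Proposition~\ref{reduction}. Then $|\g_N-\bar g|\preceq d$. To complete
the proof of Theorem~\ref{main}, it suffices to check that $(X_p,\bar g)$
converges to $(B,g_0)$.

The projection $X_p\to B$ is $(1+o(1))$-Lipschitz, and its image is
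$\e$-dense. Conversely, a minimizing geodesic of $B$ meets $O(1/d)$ of the
balls $B_{\rho_1}(p_i)$. It can be pushed off them at a cost $O(\rho_1/d)$ in
length, and outside these balls $f\leq\rho_1$. The circles, and the parts of
$X_p$ over these balls, have diameter $O(\rho_1)$. So the projection is a
Gromov--Hausdorff approximation with error tending to $0$. \qed

\medskip

The limit has Einstein constant $n-1$, whereas the metrics $\g_N$ have
Einstein constant $n-2$. The difference is due to the bubbles, which are
uniformly distributed by \eqref{equi}. When $B=S^n$, the equality $\sigma=0$,
Lemma~\ref{korn} and \eqref{ell} give $P_1\nu=0$, that is
\[
p_1+\dots+p_N=0\quad\text{in }\R^{n+1}.
\]
This has the form of the balancing condition of \cite{AP}, with equal weights
and with the first spherical harmonics as test functions. Here it normalizes
the position of the points under the conformal group. A condition of the same
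form occurs in Hintz's gluing of black holes into de Sitter space \cite{Hi}.

\medskip

Write $\g_N=g+V^2d\theta^2$ over $B-\bigcup_iB_\e(p_i)$. The Einstein
equation becomes
\[
V\Ric_g-\nabla^2V=(n-2)\,V g,\qquad \Delta_gV=-(n-2)\,V .
\]
The function $V$ is positive in the interior and vanishes on the $N$ boundary
spheres. Since $\g_N$ is smooth, $|\nabla V|=2\pi/(\e\beta)$ on each of them.
Hence $-V^2dt^2+g$ is a static vacuum metric with cosmological constant
$\Lambda>0$, and Corollary~\ref{static} follows. For $B=S^3$ it approximates
the Einstein static universe, with the dust replaced by black holes in
equilibrium. Static configurations of two black holes in de Sitter space were
found numerically in \cite{DGSW}.

\section{Examples}

We first identify $X_p$. It is the boundary of
$(B-\bigcup_iD_i)\times D^2$. Removing one more ball from $B-D_1$ amounts to
a boundary connected sum with $S^{n-1}\times[0,1]$. Therefore
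\[
X_p\cong\del\big((B-D_1)\times D^2\big)\ \#\ (N-1)\,(S^2\times S^{n-1}).
\]
In particular $\pi_1(X_p)=\pi_1(B)$ and $b_2(X_p)\geq N-1$.

\medskip

{\bf Example 1.} Let $B=S^n$. In constant curvature $1$ we have
$\Delta_E=\nabla^*\nabla+2$ on trace-free tensors, so $B$ is nondegenerate.
The first summand above is $S^{n+1}$. This proves Corollary~\ref{sums}.

\medskip

{\bf Example 2.} Let $B=S^n/\Gamma$ be a spherical space form. It is
nondegenerate for the same reason, and $\pi_1(X_p)=\Gamma$. This proves
Corollary~\ref{groups}. For $n=3$ it also shows that every spherical
three-manifold is a Gromov--Hausdorff limit of closed four-manifolds with
$\Ric_\g=\g$.

\medskip

{\bf Example 3.} The complex and quaternionic projective spaces of real
dimension at least four, and the Cayley plane, are nondegenerate by the work
of Koiso \cite{Koi}. Each of them is therefore a limit of simply connected
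Einstein manifolds of one dimension higher, with positive scalar curvature
and with $b_2\to\infty$.

\end{document}
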